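\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\def\eps{\varepsilon}
\def\d{\partial}
\def\O{\mathcal O}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\RE}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Irreversible collapse]{Irreversible collapse in the two-dimensional cubic-quintic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional Schr\"odinger equation with a focusing cubic term and a small defocusing quintic term. The latter prevents blow-up, and we ask what happens after the time $T$ at which the purely cubic solution collapses. We treat radial data with mass slightly above that of the ground state, in the stable log-log regime; this includes all such data with negative energy. We prove that the solution never re-expands. As the quintic coefficient tends to zero, at least the mass of the ground state stays concentrated at the origin, uniformly for all $t\ge T$, and an unbounded amount of kinetic energy is radiated. As a consequence, there are solutions with mass arbitrarily close to the scattering threshold which are asymptotically linear in the past and self-trapped in the future.
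\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Basic setting}
This paper is concerned with the Cauchy problem
\begin{equation}\label{eq:nls}
i\d_tu+\Delta u=-|u|^2u+\eps|u|^4u,\quad x\in\R^2,\qquad u_{\mid t=0}=u_0\in H^1(\R^2),
\end{equation}
where $0\le\eps\le1$. We write $u^\eps$ for its solution. The mass and the energy,
\[
M(u)=\|u\|_{L^2}^2,\qquad
E_\eps(u)=\frac12\|\nabla u\|_{L^2}^2-\frac14\|u\|_{L^4}^4+\frac\eps6\|u\|_{L^6}^6,
\]
are conserved, and $u^\eps$ is global as soon as $\eps>0$, see \cite{Caz}. The function $\sqrt\eps\,u^\eps(\eps t,\sqrt\eps x)$ has the same mass, and solves the equation with $\eps=1$. Letting $\eps\to0$ therefore amounts to considering broad initial data for one fixed equation.

Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$, and set $\Sigma=\{f\in H^1,\ |x|f\in L^2\}$. For $\eps>0$, Carles and Sparber \cite{CS} proved that all data in $\Sigma$ with $M(u_0)\le M(Q)$ scatter, and that stable solitary waves exist at every larger mass. (Their equation has a factor $\frac12$ in front of $\Delta$, which a dilation removes.) For scattering in $H^1$, see \cite{Cheng,Murphy,YZL}.

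Above this threshold, $u^0$ may blow up at a finite time $T$. On every interval $[0,T']$ with $T'<T$, the $H^1$ local theory gives
\begin{equation}\label{eq:cv}
u^\eps\to u^0\quad\text{in }C([0,T'];H^1),\quad\text{as }\eps\to0.
\end{equation}
The quintic term is put into the model in order to go beyond $T$, and two scenarios are conceivable. The beam may pass through its focus and widen again, or it may remain trapped in a thin filament. Our goal is to decide between them for the stable type of blow-up.

\subsection{Blow-up for the cubic equation}
For small $\tau>0$, put $\beta(\tau)=1/\log|\log\tau|$.

\begin{definition}\label{def:loglog}
A radial solution $u^0\in C([0,T[;H^1)$ blows up in the \emph{log-log regime} if there are $C>0$ and $u_*\in L^2$ such that, for $T-t$ and $R$ small,
\begin{equation}\label{eq:LL1}
C^{-1}\le(T-t)\beta(T-t)\|\nabla u^0(t)\|_{L^2}^2\le C,
\end{equation}
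\begin{equation}\label{eq:LL2}
|u^0(t)|^2\mathop{\rightharpoonup}_{t\to T}M(Q)\delta_0+|u_*|^2,\qquad
\int_{|x|<R}|u_*|^2\le C\beta(R)^2.
\end{equation}
\end{definition}

\begin{proposition}[Merle--Rapha\"el \cite{MR05a,MR03,MR04,MR05b,MR06}, Rapha\"el \cite{Ra}]\label{prop:MR}
There is $\alpha_*>0$ with the following property. Among radial $u_0\in H^1$ satisfying
\begin{equation}\label{eq:mass}
M(Q)<M(u_0)<M(Q)+\alpha_*,
\end{equation}
those for which $u^0$ blows up in the log-log regime form an open set, which contains all data with $E_0(u_0)<0$.
\end{proposition}

This theory rests on the positivity of an explicit quadratic form, established with numerical assistance in \cite{FMR}. We use the same fact, stated as Proposition~\ref{prop:spec} below.

\subsection{Beyond the blow-up time}
Our main result is the following.

\begin{theorem}[Irreversible collapse]\label{theo:main}
Let $\alpha_*>0$ be small enough, and let $u_0\in H^1(\R^2)$ be radial and satisfy \eqref{eq:mass}. Suppose that $u^0$ blows up at time $T$ in the log-log regime, for instance that $E_0(u_0)<0$. Then, for all $R>0$ and $\tau>0$:
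\begin{enumerate}
\item The solution stays concentrated forever:
\[
\lim_{\eps\to0}\,\inf_{t\ge T}\|\nabla u^\eps(t)\|_{L^2}=\infty,\qquad
\liminf_{\eps\to0}\,\inf_{t\ge T}\int_{|x|<R}|u^\eps(t,x)|^2dx\ge M(Q).
\]
\item It radiates an unbounded amount of kinetic energy:
\[
\lim_{\eps\to0}\,\inf_{t\ge T+\tau}\int_{|x|>R}|\nabla u^\eps(t,x)|^2dx=\infty.
\]
\end{enumerate}
\end{theorem}

By (1) and Section~\ref{sec:mod}, $u^\eps(t)$ is close in shape to $Q$ for all $t\ge T$, with a width which tends to zero uniformly in time. By (2) and the radial Sobolev inequality, the energy contained in $\{|x|<R\}$ tends to $-\infty$. The filament is thus a deeply bound state, even when the total energy is positive.

The limit $\eps\to0$ for $t\ge T$ was studied by Merle \cite{Me92b}, for radial data. Assuming that no mass is lost at infinity, he described the limit as the sum of a regular part and a Dirac mass at the origin. His analysis does not decide whether this Dirac mass is present after $T$. Theorem~\ref{theo:main} shows, without such an assumption, that it is present at all later times. The answer depends on the type of blow-up. Minimal mass blow-up solutions admit continuations which re-expand \cite{Me92a}, and by \cite{CS} their data scatter for every $\eps>0$.

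The formation of an oscillating filament has long been seen in simulations and predicted by formal asymptotics \cite{ZSS,Malkin,FP,FK}. We are not aware of an earlier proof that the collapse is not reversed. Tao \cite{Tao} characterized, for radial solutions in dimension at least four, a continuation in which the concentrated mass is discarded. For the critical gKdV equation, where the soliton and the radiation travel in opposite directions, the saturated problem was solved by Lan \cite{Lan}.

Our second result concerns a fixed equation.

\begin{corollary}[Capture]\label{cor:capture}
Let $\eps=1$, $M(Q)<\rho<M(Q)+\alpha_*$ and $\delta>0$. There are a radial solution $u\in C(\R;\Sigma)$ of mass $\rho$, a state $u_-\in\Sigma$ and a radius $R$ such that
\[
\lim_{t\to-\infty}\|e^{-it\Delta}u(t)-u_-\|_\Sigma=0,\qquad
\inf_{t\ge0}\int_{|x|<R}|u(t,x)|^2dx\ge M(Q)-\delta.
\]
\end{corollary}

According to \cite{CS}, the scattering operator is defined on $\{u_-\in\Sigma,\ M(u_-)\le M(Q)\}$. The corollary shows that the bound $M(Q)$ cannot be raised.

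\begin{remark}
We obtain no rate for the width of the filament. We do not show that its mass tends exactly to $M(Q)$, nor do we identify the regular part of the limit. Non-radial data are not covered.
\end{remark}

\subsection{Idea of the proof}
Formally \cite{Malkin,FP}, the width $\lambda$ and the rate of contraction $b$ of the core obey
\begin{equation}\label{eq:ode}
\d_t\lambda^2=-2b,\qquad\d_tb=-\kappa\eps\lambda^{-4},
\end{equation}
for some $\kappa>0$. This system is reversible, and it predicts re-expansion. Irreversibility comes from radiation, which is exponentially small in $1/b$, and which the core might absorb again. We never compute this radiation.

Instead, we assume that the kinetic energy outside a ball is bounded at some late time. A fast wave is either outgoing or incoming, so it is seen either at that time or at $t=0$. Hence there are no fast waves in between. We deduce that \eqref{eq:ode} is accurate over very many scales, and that $b^2+\kappa\eps\lambda^{-2}$ stays comparable to the excess mass near the core. This forces a single bounce, followed by an uninterrupted expansion. Along such an excursion the virial must change sign. But it can only increase during the bounce, by an amount fixed by the value of $b$ at the \emph{end} of the collapse. By \eqref{eq:LL2} this value is too small, a contradiction.

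The paper is organized as follows. Section~\ref{sec:ext} contains the estimates away from the origin, and Section~\ref{sec:mod} those near $Q$. In Section~\ref{sec:norad} we combine them, assuming that Theorem~\ref{theo:main} fails. Section~\ref{sec:proof} derives the contradiction and proves Corollary~\ref{cor:capture}.

\section{Exterior estimates for radial solutions}\label{sec:ext}

In this section $0<\eps\le1$, $r=|x|$, and $u$ is a radial solution of \eqref{eq:nls}. Implicit constants may depend on bounds for its mass and energy, but not on $\eps$. The conservation laws and $\|u\|_{L^4}^4\le\|u\|_{L^2}\|u\|_{L^6}^3$ give $\|\nabla u\|_{L^2}\lesssim\eps^{-1/2}$. By the radial Sobolev inequality,
\begin{equation}\label{eq:sob}
r|u|^2\lesssim\eps^{-1/2},\quad\text{and so}\quad\eps|u|^2\lesssim1\ \text{ for }r\ge\sqrt\eps.
\end{equation}

\subsection{Incoming and outgoing waves}
Following an idea of Killip, Tao and Visan \cite{KTV}, we recover outgoing waves from the future and incoming waves from the past. Put $v=r^{1/2}u$, and let $\zeta(t,r)$ be a cutoff vanishing for $r\le\sqrt\eps$. Then $z=\zeta v$, extended by zero to $\R$, solves
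\[
i\d_tz+\d_r^2z=Vz+\d_rG_1+G_0,
\]
where
\[
V=-\frac1{4r^2}-|u|^2+\eps|u|^4,\qquad G_1=2\zeta_rv,\qquad G_0=(i\zeta_t-\zeta_{rr})v.
\]
Let $U(t)=e^{it\d_r^2}$, and let $P_\pm$ be the projections onto positive and negative frequencies. For $t_-\le t\le t_+$,
\begin{equation}\label{eq:duh}
P_\pm z(t)=U(t-t_\pm)P_\pm z(t_\pm)-i\int_{t_\pm}^tU(t-t')P_\pm(Vz+\d_rG_1+G_0)(t')\,dt'.
\end{equation}
In these integrals, the kernel of $\d_r^kU(t-t')P_\pm$ equals $\Gamma_k(|t-t'|,r-r')$, up to a constant factor and complex conjugation, where
\[
\Gamma_k(\tau,X)=\int_0^\infty\xi^ke^{i\xi X+i\tau\xi^2}d\xi.
\]
The boundedness of Fresnel integrals, and a rotation of the contour by $\pi/4$, give respectively
\begin{equation}\label{eq:ker}
|\Gamma_0(\tau,X)|\lesssim\tau^{-1/2}\quad(X\in\R),\qquad
|\Gamma_k(\tau,X)|\lesssim X^{-k-1}\quad(X>0).
\end{equation}
We fix a smooth function $\zeta_0$, equal to $0$ on $]-\infty,1]$ and to $1$ on $[2,\infty[$.

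\subsection{Space-time norms}

\begin{lemma}\label{lem:str}
If $R\ge\sqrt\eps$ and $I$ is an interval with $|I|\le R^2$, then
\[
\int_I\|u(t)\|_{L^\infty(r>R)}^2dt\lesssim|I|^{1/2}R^{-1}.
\]
\end{lemma}

\begin{proof}
Let $X(I,R)=\|v\|_{L^4(I;L^\infty(r>R))}$. By H\"older's inequality, it suffices to bound $X(I,R)$. For $R\le4\sqrt\eps$ this follows from \eqref{eq:sob}.

Use \eqref{eq:duh} on $I=[t_-,t_+]$, with $\zeta=\zeta_0(r/R)$, and evaluate it for $r>4R$. The free terms are bounded in $L^4L^\infty$ by the one-dimensional Strichartz estimate. We have $\|G_k\|_{L^1}\lesssim R^{k-3/2}$, and $G_k$ is supported in $[R,2R]$. By \eqref{eq:ker}, these terms contribute $\O(|I|^{5/4}R^{-5/2})$. Next, \eqref{eq:sob} and the conservation of mass give $\|Vz\|_{L^1}\lesssim R^{-1}\|v\|_{L^\infty(r>R)}$. The bound on $\Gamma_0$ and Young's inequality in time therefore yield
\[
X(I,4R)\lesssim1+|I|^{1/2}R^{-1}X(I,R).
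\]
For $\theta\le1/4$, let $X^*(R)$ be the supremum of $X(I,R)$ over $|I|\le\theta^2R^2$. Splitting $I$ into $16$ pieces, we get $X^*(4R)\le C+C\theta X^*(R)$. We fix $\theta$ small, and conclude by induction.
\end{proof}

\subsection{Kinetic energy}
The next statement bounds the exterior kinetic energy on a time interval of any length by its values at the two endpoints.

\begin{proposition}\label{prop:ext}
Let $I=[t_-,t_+]$, let $\ell\ge0$ be a Lipschitz function on $I$, and let $\Theta:I\times{]0,\infty[}\to{]0,\infty[}$. Assume that, for some $C_0\ge1$:
\begin{enumerate}
\item[(a)] $\|\dot\ell\|_{L^2(I)}\le C_0$ and $\|\nabla u(t_\pm)\|_{L^2(r>\ell(t_\pm))}\le C_0$;
\item[(b)] $\Theta(t',R')\le C_0(R'/R)^{1/4}\Theta(t,R)$ whenever $R'\ge R/4$ and $|t'-t|\le R'^2$;
\item[(c)] $\|u(t)\|_{L^2(R<r-\ell(t)<2R)}\le C_0\Theta(t,R)$ for all $(t,R)$, and $\Theta(t,R)\ge1/C_0$ for $R\le4\sqrt\eps$.
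\end{enumerate}
Then, with a constant depending on $C_0$ but not on $I$ or $\eps$,
\begin{equation}\label{eq:ext}
\|\nabla u(t)\|_{L^2(r>\ell(t)+R)}\lesssim1+\frac{\Theta(t,R)}R,\qquad t\in I,\ R>0.
\end{equation}
\end{proposition}

\begin{proof}
Let $S$ be the supremum of the quotient of the two sides of \eqref{eq:ext}. Since $\|\nabla u\|_{L^2}\lesssim\eps^{-1/2}$, $S$ is finite, and the quotient is $\O(1)$ for $R\le4\sqrt\eps$. We estimate it at a point $(t_0,4R)$ with $R\ge\sqrt\eps$. Let $\Theta_0=\Theta(t_0,4R)$ and $\tau=|t-t_0|$. For $N\ge100C_0^2$, set
\[
\rho=R\Big(1+\frac{N\tau}{R^2}\Big)^{2/3},\qquad\nu=\frac\rho{R^2+\tau},\qquad
\zeta=\zeta_0\Big(\frac{r-\ell(t)}\rho\Big).
\]
As $\rho^2\ge R^2+N\tau$, we have $\nu\ge1/\rho$ and $|\ell(t)-\ell(t_0)|\le\rho/10$. By (b), $\Theta(t,R')\lesssim(R'/R)^{1/4}\Theta_0$ for $R'\ge\rho$. Hence, uniformly in $N$,
\begin{equation}\label{eq:cone}
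\Big\|\frac u{r-\ell}\Big\|_{L^2(r>\ell+\rho)}\lesssim\frac{\Theta_0}R,\qquad
\|\nabla u\|_{L^2(r>\ell+\rho)}\lesssim S\Big(1+\frac{\Theta_0}R\Big).
\end{equation}
We differentiate \eqref{eq:duh} in $r$, at time $t_0$, and take the $L^2$ norm over $r>\ell(t_0)+4R$. By (a) and \eqref{eq:cone}, the free terms are $\O(1+\Theta_0/R)$.

\smallbreak\noindent{\bf Step 1. The potential.}
By \eqref{eq:sob} and \eqref{eq:cone},
\[
\|\d_r(Vz)\|_{L^2}\lesssim\big(\rho^{-2}+\|u\|_{L^\infty(r>\rho)}^2\big)(1+S)(1+\Theta_0/R).
\]
The set of times at which $2^jR\le\rho\le2^{j+1}R$ has length $\O(2^{3j/2}R^2/N)$. By Lemma~\ref{lem:str}, the integral of the first factor over this set is $\O(N^{-1/2}2^{-j/4})$. The contribution of $Vz$ is thus $\O\big(N^{-1/2}(1+S)(1+\Theta_0/R)\big)$.

\smallbreak\noindent{\bf Step 2. The cutoff.}
In this step constants depend on $N$. We claim that, for $k=1,2$, convolution with $\Gamma_k(\tau,\cdot)$ has norm $\O(\nu^k)$ from $L^2(\rho<r'-\ell(t)<2\rho)$ to $L^2(r>\ell(t_0)+4R)$.

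If $\rho\le3R/2$, then $r-r'\ge R/2$ and $\nu\approx1/R$. The Hilbert--Schmidt norm is then $\O(R^{-k})$ by \eqref{eq:ker}. Otherwise $\tau\gtrsim R^2$, and we split the integral defining $\Gamma_k$ at $\xi_0=2\rho/\tau\lesssim\nu$. The low frequencies give a Fourier multiplier bounded by $\xi_0^k$. In the remaining part we translate $\xi$ by $\xi_0$. By \eqref{eq:ker}, its kernel is $\O\big((\xi_0+X^{-1})^kX^{-1}\big)$, where
\[
X=r-r'+4\rho\ge r-\ell(t_0)+\rho.
\]
Its Hilbert--Schmidt norm is $\O(\nu^k)$, which proves the claim.

By (c), $\|G_1\|_{L^2}\lesssim\Theta(t,\rho)/\rho$ and $\|G_0\|_{L^2}\lesssim(\nu+|\dot\ell|)\Theta(t,\rho)/\rho$. These terms contribute at most a constant times
\[
\Theta_0\int_I\Big(\frac\rho{(R^2+\tau)^2}+\frac{|\dot\ell|}{R^2+\tau}\Big)\Big(\frac\rho R\Big)^{1/4}dt\lesssim\frac{\Theta_0}R,
\]
where we used the Cauchy--Schwarz inequality for the term with $\dot\ell$.

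\smallbreak
Passing from $\d_rz$ to $\nabla u$ costs $\O(\Theta_0/R)$, by \eqref{eq:cone}. Altogether $S\le C_N+CN^{-1/2}S$, and we choose $N$ large.
\end{proof}

\section{Solutions close to the cubic ground state}\label{sec:mod}

This section adapts computations of Merle and Rapha\"el \cite{MR05a,MR03} to \eqref{eq:nls}. A rough profile suffices for our purposes. We write $(\cdot,\cdot)$ for the real $L^2$ product, $f=f_1+if_2$, and
\[
\Lambda=1+y\cdot\nabla,\qquad L_+=-\Delta+1-3Q^2,\qquad L_-=-\Delta+1-Q^2.
\]
Recall that $L_+\Lambda Q=-2Q$ and $L_-(|y|^2Q)=-4\Lambda Q$. With $c_*=\frac14\||y|Q\|_{L^2}^2$, we also have $(|y|^2Q,\Lambda Q)=-4c_*$.

\subsection{Decomposition}
Let $u_0$ be radial and satisfy \eqref{eq:mass}, and let $E=E_\eps(u_0)$. Fix a small universal $\delta>0$. Take $\alpha_*$ small, and $K$ large in terms of a bound for $|E|$, and consider an interval on which $\|\nabla u\|_{L^2}\ge K$. Since $E_0(u)\le E$, the variational characterization of $Q$ shows that $u$ is close to $Q$ in $H^1$, up to scaling and phase. The implicit function theorem then provides $C^1$ functions $\lambda\approx\|\nabla u\|_{L^2}^{-1}$, $\gamma$ and $b$ such that, with $y=x/\lambda$,
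\[
u=\frac{e^{i\gamma}}\lambda\big(e^{-ib|y|^2/4}Q+\varphi\big),\qquad\varphi=e^{-ib|y|^2/4}h,
\]
\begin{equation}\label{eq:orth}
(h_1,|y|^2Q)=(h_2,\Lambda Q)=(h_2,\Lambda^2Q)=0.
\end{equation}
We set $ds/dt=\lambda^{-2}$, and
\[
\eta=\frac\eps{\lambda^2},\qquad\kappa=\frac{\|Q\|_{L^6}^6}{3c_*},\qquad g=\sqrt{b^2+\kappa\eta},\qquad
\cN(f)=\int|\nabla f|^2+|f|^2e^{-|y|}.
\]
We abbreviate $\cN=\cN(\varphi)$. Then $\|\varphi\|_{H^1}+|b|+\eta+\lambda+\lambda^2|E|\le\delta$; the bound on $\eta$ comes from the conservation of energy.

Replacing $h$ by $\varphi$ changes the localized linear expressions below by $\O(|b|\cN^{1/2})$, and the quadratic ones by $\O(|b|\cN)$. Cubic and quartic terms are $\O(\delta\cN)$, because $\|\varphi\|_{L^4}^4\lesssim\delta^2\cN$.

\subsection{Mass and energy}
Fix a smooth non-increasing $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty[$. The \emph{excess mass} is
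\[
m(t,R)=\int\chi(r/R)|u(t,x)|^2dx-M(Q).
\]
It is non-decreasing in $R$.

\begin{lemma}\label{lem:static}
There are universal constants $A_0\ge2$ and $C_1\ge1$ such that, if $A=R/\lambda\ge A_0$,
\begin{align}
g^2+\cN+\|\varphi\|_{L^2(|y|<A)}^2&\le C_1m(t,R)+\O(\lambda^2+e^{-A}),\label{eq:low}\\
m(t,R)&\le C_1g^2+\O(\cN A^2\log A+\lambda^2+e^{-A}).\label{eq:up}
\end{align}
\end{lemma}

\begin{proof}
We expand the energy. The term proportional to $b(h_2,\Lambda Q)$ vanishes, and we get
\begin{equation}\label{eq:en}
\begin{aligned}
2(h_1,Q)={}&c_*b^2+\frac\eta3\|Q+h\|_{L^6}^6-2\lambda^2E\\
&+\|\nabla\varphi\|_{L^2}^2-\int Q^2(3\varphi_1^2+\varphi_2^2)+\O(b^2\cN^{1/2}+\delta\cN).
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{eq:hQ}
|(h_1,Q)|\lesssim g^2+\cN+\lambda^2|E|.
\end{equation}
On the other hand,
\begin{equation}\label{eq:ms}
m(t,R)=2(h_1,Q)+\int\chi(|y|/A)|\varphi|^2+\O(e^{-A}).
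\end{equation}
Now \eqref{eq:up} follows from the Hardy inequality $\|\varphi\|_{L^2(|y|<2A)}^2\lesssim\cN A^2\log A$.

For radial $f$, the form $(L_+f_1,f_1)+(L_-f_2,f_2)$ controls $\|f\|_{H^1}^2$, up to a multiple of $(f_1,Q)^2+(f_1,|y|^2Q)^2+(f_2,\Lambda^2Q)^2$; see \cite{We,MR03}. We apply this to $f=\chi(2|y|/A_0)\varphi$, with $A_0$ large. By \eqref{eq:orth} and \eqref{eq:hQ},
\begin{multline*}
\|\nabla\varphi\|_{L^2}^2+\int\chi(|y|/A)|\varphi|^2-\int Q^2(3\varphi_1^2+\varphi_2^2)\\
\ge c\big(\cN+\|\varphi\|_{L^2(|y|<A)}^2\big)-C\delta(g^2+\lambda^2|E|).
\end{multline*}
Adding \eqref{eq:en} and \eqref{eq:ms} gives \eqref{eq:low}.
\end{proof}

\subsection{Modulation equations}
Consider the quadratic form
\[
H(f)=\int|\nabla f|^2+\int Q\,(y\cdot\nabla Q)(3f_1^2+f_2^2).
\]

\begin{proposition}[Spectral property, \cite{FMR}]\label{prop:spec}
There is $c>0$ such that $H(f)\ge c\,\cN(f)$ for all radial $f\in H^1(\R^2)$ with
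\[
(f_1,Q)=(f_1,\Lambda Q)=(f_2,\Lambda Q)=(f_2,\Lambda^2Q)=0.
\]
\end{proposition}

For general radial $f$, the same bound holds up to a multiple of the squares of these four products.

\begin{lemma}\label{lem:dyn}
For some universal $\delta_0>0$,
\begin{align}
\d_t\lambda^2&=-2b+\O(\cN+\eta),\label{eq:lam}\\
b_s&\ge\delta_0\cN-C(b^4+\eta+\lambda^2).\label{eq:MR}
\end{align}
\end{lemma}

\begin{proof}
Let $a_1=\lambda_s/\lambda+b$, $a_2=\gamma_s-1$ and $a_3=b_s+b^2-2ba_1$. With $Z=Q+h$, the equation reads
\[
ih_s-L_+h_1-iL_-h_2+F(h)=ia_1\Lambda Z+a_2Z-a_3\frac{|y|^2}4Z+\eta|Z|^4Z,
\]
where $F(h)=Q(3h_1^2+h_2^2)+2iQh_1h_2+|h|^2h$. We test the imaginary part against $|y|^2Q$, and the real part against $\Lambda Q$ and $\Lambda^2Q$. The time derivatives disappear by \eqref{eq:orth}. The resulting system for $(a_1,a_2,a_3)$ is invertible, so $|a_j|\lesssim\cN^{1/2}+\eta$.

The first equation contains no term linear in $h$, since $(h_2,\Lambda Q)=0$. Hence $|a_1|\lesssim\cN+\eta$, which is \eqref{eq:lam}. The other two give
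\begin{align*}
c_*a_3&=2(h_1,Q)+(\RE F(h),\Lambda Q)-a_2(h_1,\Lambda Q)+\O(|a_3|\cN^{1/2}+\eta),\\
a_2&=\|\Lambda Q\|_{L^2}^{-2}(h_1,L_+\Lambda^2Q)+\O(|a_3|+\cN+\eta).
\end{align*}
By \eqref{eq:hQ}, $|a_3|\lesssim g^2+\cN+\lambda^2|E|$. When we insert \eqref{eq:en}, the terms $c_*b^2$ cancel, and
\begin{equation}\label{eq:bs}
c_*b_s=H(\varphi)-a\,(\varphi_1,L_+\Lambda^2Q)+\O(b^2\cN^{1/2}+\delta\cN+\eta+\lambda^2|E|),
\end{equation}
where $a=(\varphi_1,\Lambda Q)/\|\Lambda Q\|_{L^2}^2$.

For real $f$ we have $H(f)=(L_+f,\Lambda f)$. Together with $L_+\Lambda Q=-2Q$, this shows that the main term in \eqref{eq:bs} equals $H(\tilde\varphi)$, with $\tilde\varphi=\varphi-a\Lambda Q$. By \eqref{eq:orth} and \eqref{eq:hQ}, the four products of Proposition~\ref{prop:spec} for $\tilde\varphi$ are $\O(|b|\cN^{1/2}+g^2+\cN+\lambda^2|E|)$. Moreover $\cN\lesssim\cN(\tilde\varphi)$, by the first condition in \eqref{eq:orth} and because $(|y|^2Q,\Lambda Q)\neq0$. This proves \eqref{eq:MR}.
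\end{proof}

\section{Solutions which do not radiate}\label{sec:norad}

\subsection{Setting of the argument}
Let $u_0$ be as in Theorem~\ref{theo:main}. The second claim in (1) follows from the first one and \eqref{eq:low}. We assume that the first claim in (1), or (2), is false. Then there are $K,R_*,\tau_0>0$, a sequence $\eps\to0$ and times $t_\eps$ such that $u=u^\eps$ satisfies
\[
t_\eps\ge T,\ \ \|\nabla u(t_\eps)\|_{L^2}<K,\quad\text{or}\quad
t_\eps\ge T+\tau_0,\ \ \|\nabla u(t_\eps)\|_{L^2(r>R_*)}<K.
\]
We increase $K$ so that Section~\ref{sec:mod} applies and $K>\|\nabla u_0\|_{L^2}$. Pick $T_0<T$ with $\|\nabla u^0\|_{L^2}>2K$ on $[T_0,T[$. Let $I=[t_-,t_+]$ be the largest subinterval of $[0,t_\eps]$ which contains $T_0$ and on which $\|\nabla u\|_{L^2}\ge K$. Then
\[
\|\nabla u(t_-)\|_{L^2}=K,\qquad\|\nabla u(t_+)\|_{L^2(r>R_*)}\le K.
\]
By \eqref{eq:cv}, $\lambda$ is arbitrarily small just before $T$ when $\eps$ is small, and $|\d_t\lambda^2|\lesssim1$ on $I$. After decreasing $\tau_0$, we thus have $t_+\ge T+\tau_0$ in both cases. From now on, constants may depend on $u_0,K,R_*,\tau_0$, but not on $\eps$.

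\subsection{An envelope for the excess mass}
Let $T_1=T+\tau_0/2$. For $t\in I$ and $R>0$, define
\[
q(t,R)=\sqrt{m(t,R)_+}+\min(R,1)+\min(\lambda(t)/R,1)^2\quad\text{if }t\le T_1,
\]
and $q(t,R)=1$ if $t>T_1$. Note that $q\lesssim1$, and that $q(t,R)\le L^2q(t,LR)$ for $L\ge1$. Put $\mu(t,R)=\|u(t)\|_{L^2(R<r<2R)}$. By \eqref{eq:low} and \eqref{eq:lam},
\begin{equation}\label{eq:q}
g+\cN^{1/2}+\|\varphi\|_{L^2(|y|<R/\lambda)}+|\d_t\lambda^2|\lesssim q(t,R),\qquad\mu(t,R)\lesssim q(t,2R).
\end{equation}
In the spirit of frequency envelopes, we set
\[
\Theta(t,R)=\sup_{R'\ge R}(R/R')^{1/4}q(t,R').
\]

\begin{proposition}\label{prop:env}
For $t,t'\in I$ with $t\le T+\tau_0/4$, and for $R\le1$,
\begin{align}
\Theta(t',R)&\lesssim\Theta(t,R)\quad\text{if }|t'-t|\le R^2,\label{eq:env1}\\
\mu(t,R)+R\|\nabla u(t)\|_{L^2(r>R)}&\lesssim\Theta(t,R),\label{eq:env2}\\
|\d_tm(t,R)|&\lesssim R^{-2}\Theta(t,R)^2.\label{eq:env3}
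\end{align}
\end{proposition}

\begin{proof}
Introduce the space-time envelope
\[
\bar\Theta(t,R)=\sup\big\{(R/R')^{1/4}q(t',R');\ R'\ge R,\ t'\in I,\ |t'-t|\le R'^2\big\}.
\]
We apply Proposition~\ref{prop:ext} to $\bar\Theta$, with $\ell(t)=R_*(t-T_1)_+/(t_+-T_1)$. Condition (a) is clear. Condition (b) follows from $q(t,R)\le16q(t,4R)$, and (c) from \eqref{eq:q} and $\lambda\ge\sqrt\eps$. As $\bar\Theta\ge R$ for $R\le1$, we obtain \eqref{eq:env2} with $\bar\Theta$ in place of $\Theta$, for all $t\le T_1$. The same holds for \eqref{eq:env3}, because
\[
|\d_tm(t,R)|\lesssim R^{-1}\mu(t,R)\|\nabla u(t)\|_{L^2(r>R)}.
\]
It remains to show that $\bar\Theta(t,R)\lesssim\Theta(t,R)$; this also gives \eqref{eq:env1}.

Denote these two numbers by $\bar\Theta$ and $\Theta$. Let $R'\ge R$, $|t'-t|\le R'^2$, and $k=(R'/R)^{1/4}$, and let $L$ be large. If $LR'\ge\min(1,\sqrt{\tau_0}/2)$, or if $\lambda(t)\ge R'$, then $q(t,R')\gtrsim_L1$, so that $q(t',R')\le C_Lk\Theta$.

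Otherwise, every $t''$ between $t$ and $t'$ satisfies $t''\le T_1$ and $\lambda(t'')\lesssim R'$. Integrating the bound on $\d_tm$ at radius $LR'$, we find
\[
\sqrt{m(t'',LR')_+}+LR'\le k\big(L^{1/4}\Theta+CL^{-3/4}\bar\Theta\big).
\]
In addition, $(\lambda(t'')/LR')^2\lesssim L^{-2}q(t'',R')\le L^{-2}k\bar\Theta$. Hence
\[
q(t'',LR')\le k\big(L^{1/4}\Theta+CL^{-3/4}\bar\Theta\big).
\]
By \eqref{eq:q}, a multiple of the same quantity bounds $|\lambda(t')^2-\lambda(t)^2|/R'^2$. Since $m$ is monotone in $R$, we conclude that $q(t',R')\le k(C_L\Theta+CL^{-3/4}\bar\Theta)$. Therefore $\bar\Theta\le C_L\Theta+CL^{-3/4}\bar\Theta$, and we fix $L$ large.
\end{proof}

\subsection{The localized virial}

\begin{definition}
A \emph{window} is a triple $(t_0,R_0,w)$ with $t_0\in I$, $t_0\le T+\tau_0/8$, $w>0$ small, and $\Theta(t_0,R_0)\le w$. Its time interval is $I_0=[t_0-R_0^2,t_0+R_0^2]$.
\end{definition}

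Since $\Theta(t_0,R_0)\ge\min(R_0,1)^{1/4}$, we have $R_0\le w^4$. By \eqref{eq:env1}, $\lambda^2\lesssim wR_0^2$ on $I_0\cap I$, so $I_0$ lies in the interior of $I$. On $I_0$, \eqref{eq:env1}, \eqref{eq:q} and \eqref{eq:lam} yield
\begin{equation}\label{eq:win}
g+\cN^{1/2}\lesssim w,\qquad\d_t\lambda^2=-2b+\O(w^2),
\end{equation}
\begin{equation}\label{eq:win2}
\Theta(t,R)\lesssim w\quad\text{for }\lambda(t)w^{-1/2}\le R\le4R_0.
\end{equation}

Let $\phi$ be smooth and radial, equal to $|x|^2/2$ for $|x|\le1$ and constant for $|x|\ge2$. With $\phi_R=R^2\phi(\cdot/R)$, define
\[
p_R(t)=\frac1{2c_*}\IM\int\bar u\,\nabla\phi_R\cdot\nabla u.
\]

\begin{lemma}\label{lem:vir}
In a window, for $t\in I_0$ and $\lambda(t)w^{-1/2}\le R\le R_0$,
\begin{align}
\dot p_R&=\kappa\eps\lambda^{-4}(1+\O(w))+\O(w^2R^{-2}),\label{eq:p1}\\
p_R&=-b+\O\big(w^{3/2}+w^2\sqrt{\log(R/\lambda)}\big).\label{eq:p2}
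\end{align}
\end{lemma}

\begin{proof}
The virial identity and \eqref{eq:sob} give
\[
2c_*\dot p_R=4E+\frac23\eps\|u\|_{L^6}^6+\O\Big(\int_{r>R}\big(|\nabla u|^2+|u|^4\big)+\frac{\mu(t,R)^2}{R^2}\Big).
\]
We have $\mu(t,R')\lesssim(R'/R)^{1/4}w$ for $R'\ge R$. By \eqref{eq:env2}, \eqref{eq:win2} and the Sobolev inequality on dyadic annuli, $\|u\|_{L^\infty(r>R)}\lesssim w/R$. The remainder is therefore $\O(w^2R^{-2})$, and so is $E$. Since $\|u\|_{L^6}^6=\lambda^{-4}(\|Q\|_{L^6}^6+\O(w))$, \eqref{eq:p1} follows.

Let $A=w^{-1/2}$ and $R_1=\lambda A$, and insert the decomposition of $u$ into $p_{R_1}$. Up to errors which are exponentially small in $A$, the profile contributes $-b$. To the same accuracy, the terms linear in $h$ are multiples of $(h_2,\Lambda Q)$ and $(h_1,|y|^2Q)$, which vanish. The quadratic term is at most
\[
CA\|\varphi\|_{L^2(|y|<2A)}\|\nabla\varphi\|_{L^2}\lesssim w^{3/2}.
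\]
Finally, we sum over the dyadic radii $R'=2^jR_1\le2R$. By \eqref{eq:env2} and the Cauchy--Schwarz inequality,
\[
|p_R-p_{R_1}|\lesssim w\sum_{R'}\mu(t,R')\lesssim w\sqrt{\log(R/\lambda)}\,\|u\|_{L^2(R_1<r<4R)}.
\]
The last norm is $\O(w)$, by \eqref{eq:q} and the decay of $Q$.
\end{proof}

The square root in \eqref{eq:p2} is essential. It allows us to follow the core over many more than $1/w$ dyadic scales.

\section{Proof of the main results}\label{sec:proof}

\subsection{Motion of the core}
In this subsection we fix $c\in{]0,1[}$ and a window $(t_0,R_0,w)$, with $w$ small in terms of $c$. Implicit constants may depend on $c$; the constant $C_1$ does not. We set
\[
J=w^{-4/3},\qquad\lambda_c^2=\frac{2\kappa\eps}{c^2w^2}.
\]
Since $\eta\lesssim w^2$, we have $\lambda\gtrsim\lambda_c$ on $I_0$. An interval $I'\subset I_0$ is called \emph{regular} if $g\ge cw$ and $\lambda\le wR_0$ on $I'$.

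\begin{lemma}\label{lem:shape}
Let $I'$ be regular. Wherever $\lambda\ge\lambda_c$, we have $|\d_t\lambda^2|\ge cw$, and $\d_t\lambda^2$ has the sign of $-b$. For $l\ge\lambda_c$, the set $\{t\in I',\ \lambda\le l\}$ is an interval. Moreover,
\[
|I'|\lesssim w^{-1}\sup_{I'}\lambda^2\le wR_0^2.
\]
\end{lemma}

\begin{proof}
If $\lambda\ge\lambda_c$, then $b^2\ge c^2w^2/2$, and the first claim follows from \eqref{eq:win}. So $\lambda$ has no interior maximum above $\lambda_c$, which gives the second claim. It also bounds the time spent in $\{\lambda\ge\lambda_c\}$.

On the interval where $\lambda\le\lambda_c$, we use Lemma~\ref{lem:vir} with $R=w^{-1}\sup\lambda\approx\lambda_c/w$. It gives $\dot p_R\gtrsim w^2/\lambda_c^2$ and $|p_R|\lesssim w$. This interval thus has length $\O(\lambda_c^2/w)$.
\end{proof}

Now let $t_1$ satisfy
\begin{equation}\label{eq:t1}
|t_1-t_0|\le R_0^2/2,\qquad g(t_1)\ge2cw,\qquad\lambda_1:=\lambda(t_1)\le wR_0.
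\end{equation}
The \emph{block} of $t_1$ is the largest interval containing $t_1$ on which $|\log(\lambda/\lambda_1)|\le2J$ and $\lambda\le wR_0$.

\begin{lemma}[Almost conservation]\label{lem:block}
The block $I'$ of $t_1$ is regular, and
\[
g=g(t_1)+\O(w^{4/3})\ \text{ on }I',\qquad
\int_{I'}\kappa\eps\lambda^{-4}dt\le2g(t_1)+\O(w^{4/3}).
\]
\end{lemma}

\begin{proof}
We first work on the largest regular subinterval $I''$ of $I'$ containing $t_1$. Take $R=w^{-1}\sup_{I''}\lambda$ and $p=p_R$. Then $|I''|\lesssim wR^2$ and $\log(R/\lambda)\lesssim J$. By Lemma~\ref{lem:vir}, $p=-b+\O(w^{4/3})$, and
\[
\int_{I''}\kappa\eps\lambda^{-4}dt\le2\sup_{I''}|b|+\O(w^{4/3})\lesssim w.
\]
Using \eqref{eq:p1} and \eqref{eq:win}, we compute
\begin{align*}
\frac d{dt}(p^2+\kappa\eta)&=\kappa\eps\lambda^{-4}\big(2p-\d_t\lambda^2+\O(w^2)\big)+\O(w^3R^{-2})\\
&=\O(w^{4/3})\,\eps\lambda^{-4}+\O(w^3R^{-2}).
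\end{align*}
Hence $g^2=g(t_1)^2+\O(w^{7/3})$ on $I''$. In particular $g>cw$ there. By Lemma~\ref{lem:shape}, $I''$ does not reach the ends of $I_0$. So $I''=I'$.
\end{proof}

The next lemma says that the motion of the core accounts for the excess mass around it, with a constant which does not depend on $c$.

\begin{lemma}[Control of the excess mass]\label{lem:slave}
Assume \eqref{eq:t1} and $\lambda_1e^J\le wR_0$. Then
\[
m(t,\lambda_1e^{J/2})\le2C_1g(t_1)^2\quad\text{for }|t-t_1|\le\lambda_1^2e^J.
\]
\end{lemma}

\begin{proof}
We cannot have $\lambda=\lambda_1e^{-2J}$ at both ends of the block. Indeed, Lemma~\ref{lem:shape} would then give $\lambda_1\le\lambda_c$, whereas $\lambda\gtrsim\lambda_c$. So the block contains an interval on which $\lambda$ runs between $\lambda_1e^{J/2}$ and $\lambda_1e^J$.

Since $|\lambda_s/\lambda|\lesssim w$, the length of this interval in the variable $s$ is at least of order $J/w$. On it, $|b|\lesssim w$ and $b^4+\eta+\lambda^2\lesssim w^4$. Averaging \eqref{eq:MR}, we find a time $t'$ in it with
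\[
\cN(t')\lesssim w^2/J+w^4\lesssim w^{10/3}.
\]
Let $R'=\lambda(t')w^{-3/5}$. By \eqref{eq:up} and Lemma~\ref{lem:block},
\[
m(t',R')\le C_1g(t_1)^2+\O\big(w^{32/15}|\log w|\big).
\]
For $t$ as in the statement, Lemma~\ref{lem:shape} gives $|t-t'|\lesssim\lambda(t')^2/w=w^{1/5}R'^2$. By \eqref{eq:win2}, \eqref{eq:env1} and \eqref{eq:env3},
\[
m(t,R')=m(t',R')+\O(w^{11/5}).
\]
Both errors are $o(w^2)$, while $g(t_1)\ge2cw$. It remains to note that $R'\ge\lambda_1e^{J/2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:main}}
Given $D\ge1$, we call $t_0$ a \emph{collapsing time} if $b(t_0)>0$ and if, for $w=Db(t_0)$, there is a window $(t_0,R_0,w)$ with $\lambda(t_0)\le wR_0$.

\smallbreak\noindent{\bf Step 1. A first collapsing time.}
Let $\tau$ be small and $R_0=\tau^{1/4}$. By \eqref{eq:LL2} and \eqref{eq:cv}, for $t'<T$ close to $T$ and then $\eps$ small,
\[
q(t',R)\lesssim\beta(\tau)\quad\text{for }R_0\le R\le R_0^{1/2}.
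\]
Larger radii contribute $\O(R_0^{1/8})$ to $\Theta(t',R_0)$. So $\Theta(t',R_0)\lesssim\beta(\tau)$, and by \eqref{eq:env1} the same bound holds at all times in $[T-\tau,T]$.

By \eqref{eq:LL1} and \eqref{eq:cv}, $\lambda^2$ decreases by an amount of order $\tau\beta(\tau)$ on $[T-\tau,T-\tau/C]$, for a suitable fixed $C$. In view of \eqref{eq:win}, this interval contains a time $t_0$ with $b(t_0)\approx\beta(\tau)$. Also $\lambda(t_0)\lesssim\sqrt\tau\ll\beta(\tau)R_0$. Thus $t_0$ is collapsing, for some $D$ independent of $\tau$ and $\eps$.

We now fix the constants. We increase $D$ so that $D\ge3\sqrt{C_1}$. Let $C_2\ge1$ be such that $g\le C_2w$ in any window. Put
\[
B=4C_2D,\qquad\theta=\frac1{2C_1},\qquad c=\frac\theta{2DB^2}.
\]
Then we take $\tau$ small in terms of $c$, and finally $\eps$ small.

\smallbreak\noindent{\bf Step 2. The collapse continues until a bounce.}
Let $t_0$ be any collapsing time with $w$ small. Write $b_0=b(t_0)$ and $\lambda_0=\lambda(t_0)$. As long as $b\ge b_0/B$, \eqref{eq:win} gives $\d_t\lambda^2\le-b_0/B$. Hence there is a first time $t_1>t_0$ with $b(t_1)=b_0/B$, and
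\begin{equation}\label{eq:dur}
t_1-t_0\lesssim\lambda_0^2/w\le wR_0^2\le w^9.
\end{equation}
We say that $t_1$ is a \emph{drop} if $\kappa\eta(t_1)\le b(t_1)^2$, and a \emph{bounce} otherwise.

We claim that a drop is again a collapsing time. At a drop, $g(t_1)\le\sqrt2\,b_0/B$, while $g(t_0)\ge b_0$. By Lemma~\ref{lem:block}, $t_0$ is not in the block of $t_1$. Therefore
\begin{equation}\label{eq:gap}
\lambda_1=\lambda(t_1)<\lambda_0e^{-2J}.
\end{equation}
Lemma~\ref{lem:slave} applies, and gives $m(t_1,\lambda_1e^{J/2})\le4C_1b(t_1)^2$. Let $R_1=\lambda_1e^{J/4}$. For $R_1\le R\le\lambda_1e^{J/2}$, we get $q(t_1,R)\le2\sqrt{C_1}\,b(t_1)+\O(w^4)$. Larger radii contribute $\O(e^{-J/16})$ to $\Theta(t_1,R_1)$. Thus $\Theta(t_1,R_1)\le Db(t_1)$, and clearly $\lambda_1\le Db(t_1)R_1$. This proves the claim, provided that $t_1\le T+\tau_0/8$.

We iterate, starting from Step 1. At each drop $w$ is divided by $B$, so by \eqref{eq:dur} all times remain below $T+\tau_0/8$. Since $\lambda\ge\sqrt\eps$, \eqref{eq:gap} shows that the process ends with a bounce.

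The first iteration, however, produces a drop. Indeed, by \eqref{eq:q}, \eqref{eq:LL2} and \eqref{eq:cv}, we can fix $t''<T$, depending only on $\tau$, such that $|b(t'')|<b_0/B$ for small $\eps$. Then $t_1<t''$, so $\eta(t_1)\to0$ as $\eps\to0$, whereas $b(t_1)\approx\beta(\tau)$.

After renaming, we have found three times $t_0<t_1<t_2$, where $t_0$ is collapsing, $t_1$ is the following drop, and $t_2$ is the bounce following $t_1$. From now on we work in the window of $t_0$. On $[t_0,t_2]$, $\lambda$ decreases and $b\ge b_0/B^2$. Put $g_2=g(t_2)$. The window of $t_1$ contains $t_2$, so $g_2\le C_2Db_0/B$. Altogether,
\begin{equation}\label{eq:t2}
\frac{b_0}{B^2}\le g_2\le\frac{b_0}4,\qquad\lambda(t_2)\le\lambda_c,\qquad\lambda(t_2)<\lambda_0e^{-2J}.
\end{equation}

\smallbreak\noindent{\bf Step 3. The expansion does not stop.}
Let $t_3>t_2$ be the first time at which $g=\theta g_2$ or $\lambda=\lambda_0e^{-J}$. Up to that time $g\ge2cw$. By Lemma~\ref{lem:shape}, $t_3$ exists, $[t_0,t_3]$ is regular, and $t_3-t_0\lesssim\lambda_0^2/w$. The same lemma gives
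\[
\sup_{[t_2,t_3]}\lambda\le\max(\lambda_c,\lambda(t_3))\lesssim\lambda(t_3),\qquad t_3-t_2\lesssim\lambda(t_3)^2/w.
\]
Suppose that $g(t_3)=\theta g_2$. We apply Lemma~\ref{lem:slave} at $t_3$, and evaluate it at $t=t_2$. With $R=\lambda(t_3)e^{J/2}$, this and \eqref{eq:low} give
\[
g_2^2\le C_1m(t_2,R)+\O(w^8)\le2C_1^2\theta^2g_2^2+\O(w^8)=\frac12g_2^2+\O(w^8).
\]
This is impossible, since $g_2\gtrsim w$. Hence $\lambda(t_3)=\lambda_0e^{-J}$. This value exceeds $e^J\lambda(t_2)$, and therefore $\lambda_c$, and it is reached from below. By Lemma~\ref{lem:shape}, $b(t_3)<0$.

\smallbreak\noindent{\bf Step 4. Conclusion.}
We use Lemma~\ref{lem:vir} on $[t_0,t_3]$, with $R=\lambda_0/w$. At both endpoints, $\log(R/\lambda)\lesssim J$. Since $t_3-t_0\lesssim wR^2$, we obtain
\[
b_0\le b(t_0)-b(t_3)=(1+\O(w))\int_{t_0}^{t_3}\kappa\eps\lambda^{-4}dt+\O(w^{4/3}).
\]
The times at which $\lambda\le e^J\lambda(t_2)$ form an interval contained in the block of $t_2$. By Lemma~\ref{lem:block}, they contribute at most $2g_2+\O(w^{4/3})$ to the integral. On the two remaining intervals $|\d_t\lambda^2|\ge cw$, so their contribution is $\O(e^{-2J}\eta(t_2)/w)=o(w)$. By \eqref{eq:t2},
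\[
b_0\le2g_2+o(w)\le\frac{b_0}2+o(w).
\]
As $w=Db_0$ is small, this is a contradiction. Theorem~\ref{theo:main} is proved.\qed

\subsection{Proof of Corollary~\ref{cor:capture}}
We use a quadratic phase, as in \cite{CW}. Let $\psi_0=(\rho/M(Q))^{1/2}Q$, so that $E_0(\psi_0)<0$. For $a>0$, consider \eqref{eq:nls} with $u_0=e^{-ia|x|^2/4}\psi_0$, and write
\[
u^\eps(t,x)=\frac{e^{-ia|x|^2/(4(1-at))}}{1-at}\,\psi^\eps\Big(\frac t{1-at},\frac x{1-at}\Big),\qquad t<\frac1a.
\]
Then $\psi^\eps(0)=\psi_0$, and
\[
i\d_s\psi^\eps+\Delta\psi^\eps=-|\psi^\eps|^2\psi^\eps+\eps(1+as)^2|\psi^\eps|^4\psi^\eps.
\]
The half-line $t\le0$ corresponds to $-1/a<s\le0$, where the last coefficient is at most $1$. For $a$ large, the local theory therefore gives $\psi^\eps\in C([-1/a,0];\Sigma)$ for all $\eps\le1$. This means that $u^\eps$ scatters in $\Sigma$ as $t\to-\infty$, see \cite{CW} and \cite[Section~7.5]{Caz}.

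By Proposition~\ref{prop:MR}, $\psi^0$ blows up in the log-log regime at some time $T$, and its variance stays bounded. The formula above shows that $u^0$ satisfies \eqref{eq:LL1} and \eqref{eq:LL2}, with blow-up time $T/(1+aT)$. By Theorem~\ref{theo:main}, for $\eps$ small, $u^\eps$ keeps a mass at least $M(Q)-\delta$ in the unit ball at all later times. We fix such an $\eps$, translate in time, and rescale to $\eps=1$.\qed

\end{document}
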